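# The sharp dimension bound for higher Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an $n$-dimensional Fano manifold whose Chern characters $\mathrm{ch}_2,\dots,\mathrm{ch}_k$ are positive, where $k\le n$. We prove that every minimal family of rational curves through a general point of $X$ is $(k-1)$-Fano, and that it has dimension at least $2^k-3$ unless $X\cong\mathbb P^n$. This proves the conjectured logarithmic characterization of projective space among higher Fano manifolds. We also prove that $\mathbb P^n$ is the only smooth projective toric variety with positive $\mathrm{ch}_2$.

## 1. Introduction

We work over $\mathbb C$. A class of codimension $j$ is *positive* ($>0$), respectively *nef* ($\ge0$), if its degree on every $j$-dimensional subvariety is positive, respectively nonnegative. A Fano manifold is *$k$-Fano* if $\mathrm{ch}_j>0$ for $2\le j\le k$.

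Throughout, $n=\dim X$, $(H_x,L_x)$ is any polarized minimal family of rational curves through a general point $x\in X$, and $d=\dim H_x$.

### Known results

**Theorem (Araujo–Castravet [AC, Theorem 1.4]).** *Let $X$ be 2-Fano, with $d\geq1$.*

1. *The divisor $-2K_{H_x}-dL_x$ is ample.*
2. *$\operatorname{Pic}H_x=\mathbb ZL_x$, unless $(H_x,L_x)$ is $(\mathbb P^d,\mathcal O(2))$, $(\mathbb P^1,\mathcal O(3))$, $(\mathbb P^m\times\mathbb P^m,\mathcal O(1,1))$, or belongs to one of four explicit series of odd dimension $d\ge3$. Each member of these series contains a curve $C$ with $L_x\cdot C=1$ and $-K\cdot C=(d+1)/2$.*
3. *If $\mathrm{ch}_3(X)\ge0$ and $d\ge2$, then $H_x$ is 2-Fano of Picard number one.*

Araujo et al. [A1] asked whether $H_x$ is $(k-1)$-Fano whenever $X$ is $k$-Fano. They proved this for $k=4$ under additional numerical hypotheses. They also classified the 3-Fano manifolds that have index at least $n-2$ or are homogeneous of Picard number one.

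Suzuki [S1] and Nagaoka [N] showed, up to possible exceptions, that $X$ is covered by rational $k$-folds if $\mathrm{ch}_2,\dots,\mathrm{ch}_k$ are nef and $d\ge k^2-k-1$. Suzuki [S2] obtained this conclusion from quantitative lower bounds on the Chern characters.

It was asked in [AC] whether an $n$-Fano $n$-fold must be $\mathbb P^n$. The stronger conjecture [A1, Conjecture 1.7], in the form given in [S2, Conjecture 1.1], says that $\lceil\log_2(n+2)\rceil$-Fano suffices. Toric 2-Fano manifolds are also conjectured to be projective spaces. This is known in dimension at most eight [SSS] and in further special cases [A2]. To my knowledge, all three problems were open.

### New results

**Theorem A.** *Let $X$ be a rationally connected projective manifold with $\mathrm{ch}_2(X)>0$. If $(H_x,L_x)\cong(\mathbb P^d,\mathcal O(1))$ for some $d\ge0$, then $X\cong\mathbb P^{d+1}$.*

**Theorem B.** *Let $X$ be 2-Fano with $n\ge3$ and $\mathrm{ch}_3(X)\ge0$. Then $d\ge2$, $\operatorname{Pic}H_x=\mathbb ZL_x$, and $H_x$ is 2-Fano.*

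**Theorem C.** *Let $X$ be $k$-Fano, with $2\le k\le n$.*

1. *$H_x$ is $(k-1)$-Fano.*
2. *Either $X\cong\mathbb P^n$, or $n\ge d+2\ge2^k-1$.*
3. *There is a rational $k$-fold through $x$. For $k\ge4$, there is a generically injective morphism $\mathbb P^k\to X$ whose image contains $x$.*

The bound in (2) is sharp for every $k$. Indeed $j!\,\mathrm{ch}_j(Q^n)=(n+2-2^j)h^j$, so the quadric of dimension $2^k-1$ is $k$-Fano.

**Corollary.** *Each of the following is isomorphic to $\mathbb P^n$:*

- *a $\lceil\log_2(n+2)\rceil$-Fano manifold of dimension $n$;*
- *a smooth projective toric $n$-fold with $\mathrm{ch}_2>0$.*

The first statement follows from Theorem C(2). The second follows from Theorem A, because minimal families on toric manifolds are linear [CFH].

## 2. Preliminaries

We use the following standard facts; see [AC, §2], [Hw] and [K].

The variety $H_x$ is a component of a general fibre of the evaluation map of an irreducible family $\mathcal H$ of rational curves. All such components are deformations of one another. The tangent map $\tau:H_x\to\mathbb P^{n-1}$ is finite and birational onto its image, and $L_x=\tau^*\mathcal O(1)$. One has $d=n-1$ only for $X\cong\mathbb P^n$.

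A member $u:\mathbb P^1\to X$ is *standard* if
$$u^*T_X\cong\mathcal O(2)\oplus\mathcal O(1)^d\oplus\mathcal O^{n-d-1}.$$
General members are standard. The evaluation map is smooth along free curves. At a standard curve, $\tau$ is an immersion, and the affine tangent space of its image is the fibre of $\mathcal O(2)\oplus\mathcal O(1)^d$.

Let $\pi:P\to W$ be a $\mathbb P^1$-bundle over a smooth variety, with a section $\sigma$ whose conormal bundle is $L$. For a vector bundle $V$ on $P$,
$$\pi_*\mathrm{ch}(V)=\frac{1-e^{-L}}{L}\,\mathrm{ch}\,R\pi_*V(-\sigma).\tag{1}$$
To see this, write $\mathrm{ch}(V)=\pi^*\alpha+(\sigma+L)\pi^*\beta$. Then apply Grothendieck–Riemann–Roch, using $\sigma(\sigma+L)=0$ and $c_1(T_\pi)=2\sigma+L$.

For the universal family over $H_x$, put $T=\pi_*\mathrm{ev}^*$. This operator preserves positivity [AC, Lemma 2.7]. The Chern character formula of [AC] is the following case of (1):
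$$T\,\mathrm{ch}(X)=\frac{1-e^{-L_x}}{L_x}\bigl(\mathrm{ch}(H_x)+1+e^{L_x}\bigr).\tag{2}$$

We also need a familiar Bogomolov-type inequality.

**Lemma 1.** *Let $S$ be a smooth projective surface fibred over a curve with generic fibre $\mathbb P^1$. If a vector bundle $\mathcal Q$ is trivial on the generic fibre, then $\mathrm{ch}_2(\mathcal Q)\le0$. If equality holds, $\mathcal Q$ is trivial on every component of every fibre.*

*Proof.* After blowing up, $\mathcal Q$ has a filtration with quotients $\mathcal O(D_i)$, where the $D_i$ are vertical. By Zariski's lemma, $2\,\mathrm{ch}_2(\mathcal Q)=\sum D_i^2\le0$. Equality forces each $D_i$ to have degree zero on all fibre components. ∎

## 3. Proof of Theorem A

Put $r=d+1$. By Araujo's theorem on linear varieties of minimal rational tangents [Ar, Theorem 3.1], the evaluation map factors through a finite morphism $q:X'\to X$, with $X'$ normal. Moreover, a dense open set $X^\circ\subset X'$ is a $\mathbb P^r$-bundle over a smooth variety $T^\circ$, and the lines in its fibres are the general members of $\mathcal H$.

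We regard the members of $\mathcal H$ as curves in $X'$. By continuity, every member meeting $X^\circ$ is a line in a fibre.

Since $-K_X$ has degree $r+1$ on these lines, the ramification divisor of $q$ misses the general fibre. Shrinking $T^\circ$, we may assume that $q$ is étale on $X^\circ$. As $X$ is simply connected, we are done if $r=n$. Assume $r<n$.

### Step 1. A lower bound from vanishing

Let $B$ be a smooth projective curve, and let $B^\circ\to T^\circ$ be a nonconstant morphism from a dense open subset. The lines in the fibres form a Grassmann bundle over $B^\circ$. Let $\overline G$ be the normalization of its closure in $B\times\operatorname{Chow}(X')$. Let $G\to\overline G$ be a resolution that is an isomorphism over $B^\circ$, and let $p:G\to B$ be the projection.

The universal cycle transforms the integral class $2\,\mathrm{ch}_2(X)$ into a divisor class $D$ on $G$. For a curve $\Gamma\subset G$, the number $D\cdot\Gamma$ is the degree of $2\,\mathrm{ch}_2(X)$ on the effective 2-cycle swept out by $\Gamma$. Thus $D$ is nef.

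On the generic fibre, $D$ is $r+1$ times the Plücker class, so it is the anticanonical class. Hence $M=p_*\mathcal O(K_{G/B}+D)$ is a line bundle.

For every line bundle $M'$ of degree one on $B$, the class $D+p^*M'$ is nef and big. Kawamata–Viehweg vanishing gives $H^1(B,K_B\otimes M\otimes M')=0$ for all such $M'$. Therefore $\deg M\ge0$. Since $K_{G/B}+D-p^*M$ is represented by an effective vertical divisor,
$$D\cdot\Gamma\ge-K_{G/B}\cdot\Gamma\qquad\text{for every section }\Gamma\text{ of }p.\tag{3}$$

### Step 2. Generic limits of lines are standard

We claim that a general point of every component of every fibre of $\overline G\to B$ represents a standard curve.

After a finite base change, both $\overline G$ and its normalized universal curve have reduced fibres over $B$. For each $b\notin B^\circ$, choose any component of $\overline G_b$ and a general point on it. The generic fibre of $p$ is a Grassmannian, so weak approximation gives a section $\Gamma$ through these points.

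Compactify the lines over $\Gamma$ to a smooth surface $\pi:S\to B$ mapping to $X'$. Let $f:S\to X$ be the induced morphism. After blowing up, the tangent spaces to the lines and to the $\mathbb P^r$'s extend to subbundles $A\subset F\subset f^*T_X$. Put $N=F/A$ and $\mathcal Q=f^*T_X/F$. Then
$$D\cdot\Gamma=A^2+2\,\mathrm{ch}_2(N)+2\,\mathrm{ch}_2(\mathcal Q).$$
The last term is nonpositive by Lemma 1.

*The term $A^2$.* Each fibre of $S$ has a multiplicity-one component that is not contracted by $f$. Contract all the other components to obtain $\nu:S\to S_0$, where $S_0$ is a $\mathbb P^1$-bundle. Then $A=\nu^*T_{S_0/B}+Z$ with $Z$ exceptional. So $A^2=Z^2\le0$.

*The term $\mathrm{ch}_2(N)$.* On the generic fibre $N\cong\mathcal O(1)^d$. Adding the Riemann–Roch formulas for $N$ and $N\otimes\omega_{S/B}$ gives
$$2\,\mathrm{ch}_2(N)=\deg\pi_*N-\operatorname{length}R^1\pi_*N-\operatorname{length}R^1\pi_*(N\otimes\omega_{S/B}).$$

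The bundles $\pi_*N$ and $\Lambda=T_{G/B}|_\Gamma$ have the same generic fibre. We show that $\pi_*N\subset\Lambda$. Otherwise some local section $v$ of $\Lambda$, with $v(b)\ne0$, vanishes along $S_b$ when viewed as a section of $N$.

The normalized universal curve is smooth over $G$ at the general point of each component of the limit curve. At such points, this section of $N$ is the normal displacement of the limit curve in the direction $v(b)$. But the chosen component of $\overline G_b$ maps finitely to the Chow variety. By generic smoothness, every nonzero tangent vector at its general point displaces some component of the curve. This is a contradiction.

We conclude that $D\cdot\Gamma\le\deg\Lambda=-K_{G/B}\cdot\Gamma$. By (3), all the inequalities above are equalities.

In particular $Z=0$. If $f$ did not contract a $\nu$-exceptional curve $C$, there would be a nonzero map $T_C\to A|_C=\mathcal O_C$, which is impossible. Hence $f$ factors through $S_0$. The flag $A\subset F$ also descends, because $A$ and $\mathcal Q$ have degree zero on exceptional curves.

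On each fibre of $S_0$ we now have $A=\mathcal O(2)$, $\mathcal Q$ trivial, and $H^1(N(-2))=0$. Since $N$ has rank and degree $d$, it equals $\mathcal O(1)^d$ there. This proves the claim.

If $d=0$, then $G=B$ and we have obtained $D\cdot\Gamma=0$, contrary to positivity. So assume $d\ge1$.

### Step 3. The map $q$ is an isomorphism

Let $R\subset X'\setminus X^\circ$ be a prime divisor, and let $y\in R$ be general. The foliation defined by $X^\circ\to T^\circ$ is regular at $y$. Its local leaf $\Pi$ through $y$ lies in $R$. Otherwise all nearby local leaves would meet $R$, whereas leaves meeting $X^\circ$ stay in $X^\circ$.

Apply Step 2 to a curve $B\to X'$ that passes through $y$ and meets $X^\circ$. The limit at $y$ of the corresponding $\mathbb P^r$'s has dimension $r$ and contains $\Pi$. By Step 2, standard curves cover a dense constructible subset of this limit. This subset meets $\Pi$ arbitrarily near $y$. Hence a standard curve passes through a general point of $R$.

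The evaluation map to $X$ is smooth along standard curves and factors through $q$. So $q$ is étale in codimension one. By purity and simple connectedness, $X'=X$. We have also shown that standard curves cover $X$ outside a subset of codimension at least two.

### Step 4. A projective bundle model over $\mathbb P^1$

Choose a very free curve $B=\mathbb P^1\to X$ that avoids this subset and meets $X^\circ$. It does not lie in a fibre of $X^\circ$, because the fibres have trivial normal bundle of positive rank.

We extend the $\mathbb P^r$-bundle over $B^\circ$ to a bundle $\mathbb P(E)\to B$ of lines in a vector bundle $E$. We require that $\mathbb P(E)\dashrightarrow X$ be defined and fibrewise immersive at the general point of every fibre. This is a choice of lattice at each missing point, so it can be made étale locally.

Let $t$ be a local parameter at a missing point. Choose a family of standard curves $u_t$ through the points $B(t)$, including $t=0$. Let $F\subset u^*T_X$ be the subbundle $\mathcal O(2)\oplus\mathcal O(1)^d$.

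For $t\ne0$, choose coordinates $(z_0:z_1:w_1:\dots:w_d)$ on $\mathbb P^r_t$ in which $u_t$ is the parametrized line $w=0$. The substitutions $(z,w)\mapsto(z+Cw,C'w)$ induce all automorphisms of $\mathcal O(2)\oplus\mathcal O(1)^d$ that are the identity on $\mathcal O(2)$. We may therefore arrange that the identification $T_{\mathbb P^r}|_{w=0}\cong F$ extends to an isomorphism at $t=0$.

The tangent map identifies the small deformations of $u_t$ through $u_t(1:0)$ with an open subset of $\mathbb P(F_{(1:0),t})$. This holds at $t=0$ too. Near $(0,u_0(1:1))$, these curves foliate a smooth $(r+1)$-dimensional germ $\mathcal Y\subset B\times X$. The functions $t,w_1/z_1,\dots,w_d/z_1$ are holomorphic on $\mathcal Y$, with independent differentials.

Using $u_t(0:1)$ instead gives the same germ, since the two germs agree near $(t,u_t(1:1))$ for $t\ne0$. So $t,w_1/z_0,\dots,w_d/z_0$ are also holomorphic with independent differentials.

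The functions $w_1/z_0$ and $w_1/z_1$ have the same smooth zero divisor. Their ratio $z_1/z_0$ is therefore holomorphic, and it restricts to a coordinate on $u_t$. Thus $(t,z_1/z_0,w/z_0)$ is a coordinate system on $\mathcal Y$. The chosen homogeneous coordinates give the required extension.

### Step 5. The contradiction

Let $G_0=\operatorname{Gr}(2,E)$. Choose the resolution $G$ of Step 1 so that it has a birational morphism $\mu:G\to G_0$. Then $\mu_*D\equiv-K_{G_0/B}+\delta\cdot(\text{fibre})$ for some $\delta$.

Take a section $\Gamma$ through general points of the special fibres of $G_0$. Let $S_0\subset\mathbb P(E)$ be its ruled surface, and resolve $S_0\dashrightarrow X$ by $\nu:S\to S_0$. Define $F$ and $\mathcal Q$ as in Step 2.

By Step 4, $F$ agrees with $\nu^*T_{\mathbb P(E)/B}$ away from the exceptional curves. The bundle $T_{\mathbb P(E)/B}|_{S_0}$ has a filtration by subbundles with line bundle quotients. After further blowups, so does $F$, and corresponding quotients differ by exceptional divisors. Adding an exceptional divisor to a pullback cannot increase its self-intersection. Together with Lemma 1, this gives
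$$D\cdot\Gamma\le2\,\mathrm{ch}_2(T_{\mathbb P(E)/B})\cdot S_0=2\deg E-(r+1)\deg E'=-K_{G_0/B}\cdot\Gamma,$$
where $S_0=\mathbb P(E')$. Hence $\delta\le0$.

Since $D$ is nef, the negativity lemma shows that $\mu^*\mu_*D-D$ is effective. It is also vertical. Split $E$ into line bundles, and let $\Gamma_0$ be the section given by the sum $E'_0$ of two summands of largest degree. Its strict transform satisfies
$$D\cdot\Gamma_0\le2\deg E-(r+1)\deg E'_0\le0.$$
But the lines over $\Gamma_0$ sweep out a surface in $X$. This contradicts $\mathrm{ch}_2(X)>0$. ∎

## 4. Veronese families and Theorem B

**Proposition 2.** *Let $X$ be 2-Fano with $(H_x,L_x)\cong(\mathbb P^d,\mathcal O(m))$, where either $m=2$ and $d\ge1$, or $(d,m)=(1,3)$. Then there is an effective 3-cycle $Y$ with $\mathrm{ch}_3(X)\cdot Y\le-1$. If $m=2$, we can take $(-K_X)^3\cdot Y=2(d+2)^3$.*

*Proof.* Put $e=d+2$. A line in $H_x\cong\mathbb P^d$ sweeps out a 2-cycle $C$, which we call a cone. By (2) and [AC, Lemma 2.7],
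$$2\,\mathrm{ch}_2(X)\cdot C=4-m,\qquad K_X^2\cdot C=e^2m.\tag{4}$$
We will repeatedly use that $2\,\mathrm{ch}_2(X)$ has degree at least one on every surface.

Let $u:\ell=\mathbb P^1\to X$ be a general member of $\mathcal H$. Put $Z=\ell\times_X\overline{\mathcal M}_{0,1}(X,[u])$, and let $L$ be the cotangent line at the marked point. The class $L$ is nef on the fibres of $Z\to\ell$: in a complete one-parameter family of stable maps, a contracted marked section has nonpositive self-intersection.

The curve $u$ defines a section $s$ of $Z\to\ell$. Its normal bundle has fibres $H^0(N_u(-y))$, so it is $\mathcal O(-1)^d$. Also $L\cdot s=-2$. For general $y\in\ell$, the component of $Z_y$ through $s(y)$ is a copy of $H_x$.

The variety $\tau(H_x)$ is not linear. We can therefore choose a subbundle $\mathcal O(-1)\subset\mathcal O(-1)^d$ on which its second fundamental form is nonzero at a general $y$. Let $W\subset Z$ be the closure of the union of the lines through the points $s(y)$ in this direction.

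**(a) The map $W\to\ell$ is smooth along $s$.** This is clear if $d=1$, so let $m=2$. Suppose it fails at $s(y)$. Then the cycle $W_y$ has multiplicity at least two there. Let $\Gamma_i$ be its components through $s(y)$, with multiplicities $m_i$.

The tangent map embeds an analytic neighbourhood of $s(y)$ in $Z_y$, and $\sum m_i\deg\tau_*\Gamma_i\le2$. So each $\Gamma_i$ is smooth at $s(y)$. It follows that $\sum m_i=2$ and $\deg\tau_*\Gamma_i=1$.

Since $L$ is nef and $L\cdot W_y=2$, we get $L\cdot\Gamma_i=1$. Thus $\tau$ has no base point on $\Gamma_i$. In other words, all stable maps over $\Gamma_i$ are immersive at the marked point.

Let $C_i\neq0$ be the cycle swept out by $\Gamma_i$. By the first equality in (4), the limit of the cones is exactly $\sum m_iC_i$.

On the universal curve over $\Gamma_i$, with marked section $\sigma$, the class $-K_X-e(\sigma+L)$ is vertical and has degree zero on $\sigma$. Zariski's lemma gives $K_X^2\cdot C_i\le e^2$. The second equality in (4) forces equality. So this vertical class is numerically trivial, and by stability every fibre is irreducible.

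These stable maps have no automorphisms, being immersive at the marked point. The family over the normalization $\mathbb P^1$ of $\Gamma_i$ is therefore $\mathbb F_1$, with its $(-1)$-section contracted in $X$. We obtain a morphism $\mathbb P^2\to X$ that restricts to $u$ on a line. The pencil of lines through a general point of $\ell$ then gives a curve of $L_x$-degree one in $H_x$. This contradicts $m=2$.

**(b) A $\mathbb P^1$-bundle over $\mathbb F_1$.** By (a), $s^2=-1$ on $W$. Resolve $W$ and contract the fibre components that do not meet $s$. This identifies an open set $W^\circ\subset W$ with the complement of finitely many points in $\mathbb F_1$. We choose $W^\circ$ to contain $s$ and to parametrize only free curves. If $f$ is the fibre class, then $L$ extends as $ms+(m-2)f$.

The universal curve over $W^\circ$ extends to a $\mathbb P^1$-bundle $\pi:P\to\mathbb F_1$ with a section $\sigma$. Indeed, near the fibre over $y$, a pluri-anticanonical divisor avoiding $u(y)$ gives a multisection disjoint from $\sigma$. Its barycentre is a section disjoint from $\sigma$. So near this fibre the bundle is $\mathbb P(\mathcal O\oplus L)$, which extends.

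The evaluation map $g:P\dashrightarrow X$ is defined over $W^\circ$. The class $g^*(-K_X)$ extends as $A=e(\sigma+L+f)$. Let $S_y\cong\mathbb F_m$ be the fibre of $P$ over $y\in\ell$.

**(c) The map $g$ is a morphism.** First let $m=3$. By (4), the limit of the cones at any $y$ is exactly $g_*S_y$. Take $j$ with $-jK_X$ very ample. On a blowup of $S_y$, write $jA=M+Z'$, where $M=g^*(-jK_X)$ and $Z'$ is the base divisor.

The classes $A$ and $M$ are nef and big on this surface, and $M^2=(jA)^2$ by (4). Hence $A\cdot Z'=Z'^2=0$, and $Z'=0$ by the Hodge index theorem. So there are no base points on $S_y$.

Now let $m=2$. The pair $(P,\sigma)$ is determined by an extension class in $H^1(\mathbb F_1,2s)=\mathbb C$. This class is nonzero, because over $s$ the pair is $\ell\times\ell$ with its diagonal. Applying our construction to a line on $Q^3$ therefore gives the same $P$. It also gives a birational morphism $P\to Q^3$ under which $A$ is the pullback of $\mathcal O(e)$.

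Thus $g$ descends to $\bar g:Q^3\dashrightarrow X$, and the base locus of $\bar g$ pulls back to that of $g$. It misses $\ell$ and the hyperplane section that is the image of a general $S_y$. In particular it is finite.

The map $\bar g$ is immersive along $\ell$. Indeed, its differential induces maps
$$\mathcal O(2)\to\mathcal O(2),\qquad\mathcal O(1)\to\mathcal O(1)^d,\qquad\mathcal O\to\mathcal O^{n-d-1}$$
on the graded pieces of $T_{Q^3}|_\ell$ and $u^*T_X$. At a general $y$ these are given by $du$, $d\tau$, and the second fundamental form in the chosen direction. They are nonzero there, hence injective everywhere. (This is a version of Mok's parallel transport of the second fundamental form [M].)

Suppose $z\in Q^3$ is a base point. The fibre over $z$ of the graph of $\bar g$ has dimension two. So on a resolution, some exceptional divisor over $z$ maps onto a surface in $X$.

The pullback of the tangent hyperplane section at $z$ contains this divisor with multiplicity at least two. The hyperplane section itself meets $\ell$, so it is not contracted. It is linearly equivalent to a general cone, and (4) gives $2\ge2+1$. Hence $g$ is a morphism.

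**(d) The third Chern character.** Put $Y=g_*[P]$ and $V=g^*T_X$. The sheaf $R^1\pi_*V(-\sigma)$ has finite length. The bundle $\pi_*V(-\sigma)$ has a filtration with torsion-free quotients whose reflexive hulls are
$$\pi_*T_\pi(-\sigma),\qquad T_{\mathbb F_1/\ell},\qquad N,$$
where $N$ extends the normal bundle of $W^\circ$ in $Z$.

The bundle $N(-s)$ has rank $d-1$ and is trivial both on the generic fibre and on $s$. By Lemma 1, $\mathrm{ch}_2(N)\le-(d-1)/2$. Therefore
$$\mathrm{ch}\,R\pi_*V(-\sigma)=1+\exp(L)+d+c+\varepsilon,$$
where $c$ is a divisor class with $c\cdot f=d+1$ and $c\cdot s=-d$, and $\varepsilon\le-(d-1)/2$. Formula (1) gives
$$\mathrm{ch}_3(X)\cdot Y=\varepsilon-\tfrac12L\cdot c+\tfrac{d+2}{6}L^2.$$
This is at most $-(d+5)/6$ when $m=2$, and at most $-1$ when $(d,m)=(1,3)$. Finally, $A^3=2e^3$ when $m=2$. ∎

*Proof of Theorem B.* If $d\le1$, then $H_x$ is a point or $(H_x,L_x)\cong(\mathbb P^1,\mathcal O(m))$ with $m\le3$. Theorem A and Proposition 2 exclude these cases. So $d\ge2$, and $H_x$ is 2-Fano of Picard number one by [AC]. Proposition 2 excludes the remaining exception $(\mathbb P^d,\mathcal O(2))$. ∎

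## 5. Projective manifolds of small codimension

In this section $V\subset\mathbb P^{v+c}$ is smooth, irreducible and nondegenerate, of dimension $v$ and codimension $c\ge1$. Its hyperplane class is $h$. The bundle $E=N_V(-1)$ is globally generated, and $c_1(E)=K_V+(v+1)h$.

We use the following theorems.

- **Zak, Fulton–Hansen** [L, §3.4]. A hyperplane is tangent to $V$ along a set of dimension at most $c-1$. If $v\ge2c-3$, the secant variety fills $\mathbb P^{v+c}$. If also $v\ge c$, so does the tangent variety.
- **Barth–Larsen** [L, §3.2]. One has $\pi_i(\mathbb P^{v+c},V)=0$ for $i\le v-c+1$. In particular, $V$ has the integral cohomology of projective space in degrees at most $v-c$.
- **Hwang–Mok** [Hw, Proposition 1.5 and Theorem 2.5]. Suppose $\operatorname{Pic}V=\mathbb Zh$, $c_1(E)=gh$ and $v\ge2g+1$. Then the lines through a general point form a smooth, irreducible, nondegenerate subvariety of $\mathbb P^{v-1}$ of codimension $g$.

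**Lemma 3.** *Suppose $v,c\ge2$ and $-K_V\cdot C>\frac34v\,(h\cdot C)$ for every curve $C$. Then $\operatorname{Pic}V=\mathbb Zh$, $V$ is covered by lines, and $c_1(E)=gh$ with $g\ge2$.*

*Proof.* The manifold $V$ is Fano. Its minimal rational curves have anticanonical degree at most $v+1$, so they are lines. If $v=2$, then $V$ is a plane or a quadric, contrary to $c\ge2$.

If $v\ge3$, the pseudoindex exceeds $v/2+1$, so the Picard number is one [W]. Finally, $g\le1$ would make $V$ linear or a quadric, by Kobayashi–Ochiai. ∎

**Lemma 4.** *Suppose $\operatorname{Pic}V=\mathbb Zh$, $c_1(E)=gh$ and $v\ge2g+1$.*

1. *If $g<c$, then $v\le c+2g-1$.*
2. *If $v\ge\max(c,\,2c-3,\,3g-2)$, then $c\le2g-1$.*

*Proof.* Let $\mathcal C\subset\mathbb P^{v-1}$ be the variety of lines through a general point.

(1) On each such line, $E$ has at least $c-g$ trivial summands. So the hyperplanes tangent along the line form a space of dimension at least $c-g-1$.

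The hyperplanes tangent at the point form a $\mathbb P^{c-1}$. By Zak's theorem, each is tangent along a family of lines in $\mathcal C$ of dimension at most $c-2$. Counting pairs gives
$$(v-1-g)+(c-g-1)\le2c-3.$$

(2) The tangent variety of $V$ fills the ambient space. Hence the second fundamental form gives a map $\mathrm{II}(w,\cdot)$ of rank $c$ for a general tangent vector $w$.

The secant variety of $\mathcal C$ fills $\mathbb P^{v-1}$, so $w=w_1+w_2$ with both $w_i$ in the cone over $\mathcal C$. Since $\mathrm{II}$ vanishes on this cone, each $\mathrm{II}(w_i,\cdot)$ has rank at most $g$. Both images contain $\mathrm{II}(w_1,w_2)=\frac12\mathrm{II}(w,w)\ne0$. Thus $c\le2g-1$. ∎

The next lemma is the arithmetic input. The idea of forcing Chern roots to be integers goes back to Barth–Van de Ven and Hartshorne (see [Ha]). Fedorov [Fe] recently obtained such a factorization by another method, assuming $\deg V<\dim V$. Our estimate is modelled on Pólya's theorem on integer-valued entire functions.

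**Lemma 5.** *If $c_1(E)=gh$ with $g$ a positive integer, and $v\ge3c+12g$, then*
$$c(E)=\prod_{i=1}^c(1+y_ih)$$
*in cohomology, with positive integers $y_i$.*

*Proof.* Put $m=6g+c$, so that $2m\le v-c$. By Barth–Larsen, the factorization holds with complex numbers $y_i$. The same theorem gives a continuous map $\mathbb{CP}^m\to V$ that pulls $h$ back to the hyperplane class.

The ring $K(\mathbb{CP}^m)$ is generated by a class with Chern character $e^h-1$. Expanding $\sum e^{y_ih}$ in powers of $e^h-1$ gives the Schwarzenberger conditions: $\sum_if(y_i)\in\mathbb Z$ for every integer-valued polynomial $f$ of degree at most $m$.

The Schur classes of $E$ are nef [L, §8.2]. The $j$-th power sum is an alternating sum of hook Schur polynomials. On the other hand, $c_1^j$ is a sum of all Schur polynomials of degree $j$ with positive integer coefficients. Hence
$$\Bigl|\sum_iy_i^j\Bigr|\le g^j\qquad(1\le j\le m).$$

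Consider the integer-valued polynomials
$$f_{2s+1}(t)=\frac{t\prod_{l=1}^s(t^2-l^2)}{(2s+1)!},\qquad f_{2s+2}(t)=f_{2s+1}(t)\,\frac{t-s-1}{2s+2}.$$
For $s\ge3g$ and $2s+1\le m$, estimating coefficient by coefficient gives
$$\Bigl|\sum_if_{2s+1}(y_i)\Bigr|\le\frac{(s!)^2}{(2s+1)!}\;g\prod_{l=1}^s\Bigl(1+\frac{g^2}{l^2}\Bigr)\le4^{-s}\,\frac{\sinh\pi g}{\pi}<1.$$
For $f_{2s+2}$ the bound is multiplied by $(g+s+1)/(2s+2)\le1$. Therefore $\sum_if_j(y_i)=0$ for $6g+1\le j\le6g+c$.

These $f_j$ span the products of $f_{6g+1}$ with all polynomials of degree less than $c$. By interpolation, $f_{6g+1}(y_i)=0$ for every $i$. So the $y_i$ are integers.

No $y_i$ is negative, because the Chern classes of $E$ are nef. Finally, the tangent variety fills the ambient space. So the section of $E$ defined by a general point has a nonempty zero locus, of codimension $c$. Thus $c_c(E)\ne0$, and no $y_i$ vanishes. ∎

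## 6. The dimension bound

Theorem C is clear for $\mathbb P^n$, so assume $X\not\cong\mathbb P^n$. Then $a:=d+2\le n$.

For $k=2$, Theorem A gives $a\ge3$. The other assertions then follow from [AC, Theorems 1.4 and 1.5]. Assume from now on that $k\ge3$.

### The tower of minimal families

Following Suzuki [S1], we iterate the construction of minimal families. Put $H_1=H_x$. By Theorems A and B, $H_1$ is 2-Fano, $\operatorname{Pic}H_1=\mathbb ZL_x$, and $H_1\not\cong\mathbb P^d$.

Let $H_2$ be a minimal family on $H_1$. Its curves have anticanonical degree at most $d$, so they have $L_x$-degree one. Thus $\tau$ maps them isomorphically to lines.

Through a general point of $H_1$, such curves are determined by their tangent directions. They are also standard, since they are free and their normal bundles inject into a sum of copies of $\mathcal O(1)$. Hence $H_2$ is embedded in $\mathbb P^{d-1}$. It is not linear, by Theorem A applied to $H_1$.

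For $i\ge2$, if $H_i$ is covered by lines, let $H_{i+1}$ be a component of its variety of lines through a general point. We write $h$ for each polarization and $T$ for each transfer operator. Set
$$n_i=\dim H_i,\qquad a_i=n_i+i+1,\qquad b_i=a_i-a_{i+1}.$$
Thus $a_1=a$, and $H_{i+1}\subset\mathbb P^{n_i-1}$ has codimension $b_i$. For $i\ge2$, the bundle $E_i=N_{H_i}(-1)$ has rank $b_{i-1}$, and it has degree $b_i$ on the lines of $H_{i+1}$.

We have $Th=1$, and $T(h\alpha)=hT\alpha$ for $\alpha$ of positive degree. Put $\beta_i=(n_i+1)e^h-1-\mathrm{ch}(H_i)$, which has no constant term. Formula (2) and the normal sequence give
$$T\beta_i=\frac{e^h-1}{h}\,\mathrm{ch}E_{i+1},\qquad\mathrm{ch}E_i=b_{i-1}+e^{-h}\beta_i,\qquad T\,\mathrm{ch}(X)=\frac{1-e^{-h}}h(ae^h-\beta_1).$$
Writing $P_s=s!\,\mathrm{ch}_s(E_2)$, we obtain
$$j!\,T^2\mathrm{ch}_j(X)=ah^{j-2}-2\sum_{l\ge1}\binom j{2l}h^{2l-2}P_{j-2l},\qquad T\,\mathrm{ch}E_i=\frac{1-e^{-h}}h\,\mathrm{ch}E_{i+1}.\tag{5}$$

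Whenever $j\le k$ and $H_j$ exists, the number $p_j=j!\,T^j\mathrm{ch}_j(X)$ is positive. By (5),
$$\begin{aligned}p_2&=a-2b_1,&p_3&=a-6b_2,\\p_4&=p_2-12(2b_3-b_2),&p_5&=a-30b_2-120(b_4-b_3).\end{aligned}\tag{6}$$
Stopping one step earlier gives identities of divisor classes on $H_3$ and $H_4$:
$$6\bigl(a_3h-4c_1(E_3)\bigr)=(2p_2+3p_3)h+4!\,T^3\mathrm{ch}_4(X),\tag{7}$$
$$24\bigl(a_4h-5c_1(E_4)\bigr)=(6p_2+11p_3+6p_4)h+5!\,T^4\mathrm{ch}_5(X).\tag{8}$$
Finally, (2) gives
$$\mathrm{ch}_3(H_1)=T\mathrm{ch}_4(X)+\tfrac12h\,T\mathrm{ch}_3(X)+\tfrac{p_2-4}{24}h^3.\tag{9}$$

### The case $k=3$

By (5), the class $ah-6c_1(E_2)$ is positive on $H_2$. A general curve section has degree $\delta\ge2$. If its genus is $g$, then $c_1(E_2)$ has degree $2\delta+2g-2\ge\delta$ on it. Hence $a\ge7$.

The other assertions of Theorem C follow from Theorem B and [AC, Theorem 1.5]. The latter produces a rational threefold unless $(H_x,L_x)\cong(\mathbb P^2,\mathcal O(2))$, which we have excluded.

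### The cases $k\ge4$

**Proposition 6.** *If $k\ge4$, then $p_2\ge13$, and both $H_2$ and $H_3$ have Picard group $\mathbb Zh$ and are covered by lines. If $k\ge5$, then*
$$\mathrm{ch}E_3=\sum_{i=1}^{b_2}e^{y_ih}$$
*with $b_2\geq1$ and positive integers $y_i$.*

*Proof.* Put $v=n_2$. Since $p_2=v+3-b_1\ge1$, we have $a\le2v+5$. Positivity of $ah-6c_1(E_2)$ then gives
$$-K_{H_2}\cdot C>\tfrac{4v+1}{6}\,(h\cdot C)$$
for every curve $C$.

Apply the Araujo–Castravet classification to $H_1$. This inequality leaves only the exceptions $(\mathbb P^1,\mathcal O(2))$, $\mathbb P^1\times\mathbb P^1$ and $\mathbb P^2\times\mathbb P^2$ for $H_2$. In every case $c_1(E_2)=\gamma h$ for an integer $\gamma\ge1$, and
$$6\gamma+1\le a\le2v+5,\qquad\text{so}\qquad v\ge3\gamma-2.\tag{10}$$

**The case $\gamma\le2$.** By Kobayashi–Ochiai and Fujita's classification of del Pezzo manifolds [Fu], $(H_2,h)$ is one of the following:

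- a quadric, a cubic, or an intersection of two quadrics;
- a linear section of $\operatorname{Gr}(2,5)$ of dimension $4$, $5$ or $6$;
- $\mathbb P^2\times\mathbb P^2$.

Suppose $H_2$ is a conic. Then $a=7$ and $p_2=1$. Proposition 2, applied to $H_1$, gives an effective cycle $Y$ with $h^3\cdot Y=2$ and $\mathrm{ch}_3(H_1)\cdot Y\le-1$. But (9) gives $\mathrm{ch}_3(H_1)\cdot Y>-1/4$. Hence $v\ge2$.

By (5), the class $p_2h^2-12P_2$ is positive on surfaces in $H_2$. For $\mathbb P^2\times\mathbb P^2$ we have $p_2=1$, while $h^2=P_2=2$ on $\mathbb P^1\times\mathbb P^1$. For a section of $\operatorname{Gr}(2,5)$ we have $p_2\le8$, while $h^2=5$ and $P_2=4$ on a surface section. Both cases are impossible.

For the three complete intersections, $P_2$ is $h^2$, $4h^2$ or $2h^2$. Hence $p_2\ge13$ and $v\ge11$. Then $H_3$ is a complete intersection of type $(2)$, $(2,3)$ or $(2,2)$, of dimension at least eight. All the assertions follow.

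**The case $\gamma\ge3$.** Now $\operatorname{Pic}H_2=\mathbb Zh$ and $v\ge2\gamma+1$. By Hwang–Mok, applied to $H_2$ in its span, $H_3$ is nondegenerate of codimension $b_2=\gamma$. By (10), $n_3\ge2b_2-3\ge b_2$.

By (7), Lemma 3 applies to $H_3$. So $\operatorname{Pic}H_3=\mathbb Zh$, $H_3$ is covered by lines, and $b_3\ge2$. Formula (7) also gives $n_3\ge4b_3-3$.

Lemma 4(2) now yields $b_2\le2b_3-1$. Since $p_4>0$, we get $p_2\ge13$.

Suppose $k\ge5$. By Hwang–Mok, $H_4$ is nondegenerate of codimension $b_3\ge2$ and dimension $n_4\ge3b_3-4\ge2$. By (8), Lemma 3 applies to $H_4$, and $n_4\ge5b_4-4\ge2b_4+1$.

If $b_4<b_3$, Lemma 4(1) gives
$$a_4\le b_3+2b_4+4\le3b_3+2.$$
But (7) gives $6(a_4-3b_3)=2p_2+3p_3+p_4\ge30$. Hence $b_4\ge b_3$.

Now (6) gives $a\ge30b_2+1$ and $p_2\ge24b_3-12b_2+1$. Therefore
$$n_3=\frac{a+p_2}{2}-b_2-4\ \ge\ 8b_2+12b_3-3\ \ge\ 3b_2+12b_3.$$
Lemma 5, applied to $H_3$, completes the proof. ∎

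*Proof of Theorem C(2).* For $k=4$, we have $a=p_2+2b_1\ge15$. Let $k\ge5$, and put
$$\varphi_j(t)=(t+1)^j-2t^j+(t-1)^j.$$
This polynomial has nonnegative coefficients, so it is convex on $[0,\infty)$.

By (5) and Proposition 6, $j!\,T^3\mathrm{ch}_j(X)$ is $h^{j-3}$ times
$$a-b_1\varphi_j(0)-\sum_i\bigl(\varphi_j(y_i)-\varphi_j(y_i-1)\bigr).\tag{11}$$
This number is positive for $3\le j\le\min(k,n_3+3)$. By convexity and $b_1,b_2\ge1$, it is at most $a-\varphi_j(1)=a-2^j+2$. Hence $a\ge2^j-1$ for these $j$.

Suppose $k>n_3+3$, and take $j=n_3+3\ge4$. Since $b_1<a/2$ and $b_2<a/6$, we get
$$2^j-1\le a<3a_3=3(j+1),$$
which is impossible. So $k\le n_3+3$, and $a\ge2^k-1$. ∎

## 7. Linear subspaces and positivity on $H_x$

It remains to prove Theorem C(1) and (3) for $k\ge4$.

### The tower reaches $H_k$

We claim that $H_1,\dots,H_{k-1}$ have Picard group $\mathbb Zh$ and are covered by lines, and that $H_{i+1}$ is the whole variety of lines through a general point of $H_i$.

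For $i=1$ the last assertion holds because $n_2>b_1$: two components of that smooth variety would meet in $\mathbb P^{d-1}$. For $i=2,3$, use the proof of Proposition 6 and Hwang–Mok. This settles $k=4$.

Let $k\ge5$. By (5), the Chern roots of $E_{i+1}$ are obtained from those of $E_i$ by replacing each $yh$ by $h,2h,\dots,yh$. Also
$$\varphi_k(y)-\varphi_k(y-1)\ge k(k-1)y^{k-3}\qquad(y\ge1).$$
Suppose the tower is constructed up to $H_i$, where $2\le i\le k-1$, and write $c_1(E_i)=b_ih$. Positivity of (11) for $j=k$ gives
$$b_i\le\sum_ly_l^{\,k-3}<\frac{a}{k(k-1)}.$$
Since $a_2=(a+p_2)/2>a/2+6$ and $a\ge2^k-1$, it follows that
$$n_i-2b_i>\frac a2+6-\frac ak-k\ge3.$$
By Hwang–Mok and Barth–Larsen, $H_{i+1}$ exists, is the whole variety of lines, and has Picard group $\mathbb Zh$. The claim follows by induction.

*Proof of Theorem C(3).* A point of $H_k$ gives a line in $H_{k-1}$, then a plane in $H_{k-2}$, and so on. We arrive at a subvariety $(\mathbb P^{k-1},\mathcal O(1))\subset(H_1,L_x)$ through a general point.

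This subvariety avoids the finite set of curves that are singular at $x$. Otherwise $H_1$ would be covered by lines through a fixed point, and would be $\mathbb P^d$. By [AC, Lemma 2.3], the curves it parametrizes are the images of the lines through a point under a generically injective morphism $\mathbb P^k\to X$. ∎

### Cycles on $H_x$

The following argument is in the spirit of Esnault–Levine–Viehweg [ELV].

**Lemma 7.** *For $j\le k-1$, the group of $j$-cycles on $H_1$ modulo numerical equivalence has rank one.*

*Proof.* For $s\le k-1$, successive general points of $H_1,\dots,H_{s+1}$ determine flags $\Lambda_0\subset\dots\subset\Lambda_s$ of linear spaces in $\tau(H_1)$. By the claim above, these flags form an irreducible open subset of the variety of all such flags.

Let $M_s$ be the normalization of the closure of the resulting family of $s$-planes. Then $M_0=H_1$, and the universal plane over $M_s$ maps to $H_1$ by normality.

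For $s\le k-2$, the pencils of hyperplanes in members of $M_{s+1}$ form a proper covering family of rational curves on $M_s$. We show by induction that a rational function on $M_s$ that is constant on general pencils is constant.

The $s$-planes containing a general $\Lambda_{s-1}$ form $H_{s+1}$, and the pencils among them are its lines. Since $H_{s+1}$ has Picard number one and is covered by lines, the function is constant on it. This settles $s=0$. For $s>0$, the function induces one on $M_{s-1}$ that is again constant on general pencils, and induction applies.

By Campana's quotient theorem [K, IV.4.16], any two points of $M_s$ are therefore joined by a chain of pencils of bounded length.

Let $Z\subset M_s$ have dimension $i\ge1$. After a generically finite cover of $Z$, such chains join its generic point to a fixed point. Two sections of a $\mathbb P^1$-bundle differ by the pullback of a divisor class. Hence $Z$ is rationally equivalent to a $\mathbb Q$-combination of cycles swept out by $(i-1)$-dimensional families of pencils.

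A pencil of hyperplanes sweeps out its $(s+1)$-plane once. So the cycle on $H_1$ swept out by $Z$ is equivalent to one swept out by an $(i-1)$-cycle on $M_{s+1}$.

Iterating from $s=0$, every $j$-cycle on $H_1$ is equivalent to a $\mathbb Q$-combination of members of $M_j$. These are all numerically equivalent, because $M_j$ is irreducible. ∎

*Proof of Theorem C(1).* For $k=4$, use Theorem B, formula (9), and $p_2\ge13$.

Let $k\ge5$ and $2\le j\le k-1$. By Lemma 7, $j!\,\mathrm{ch}_j(H_1)\equiv q_jh^j$ for a number $q_j$. Apply $T^2$, noting that $n_3\ge j-2$. The formulas for $T\beta_1$ and $T\,\mathrm{ch}E_2$ give
$$q_j=a_2-1-\sum_i\varphi_j(y_i).$$

We claim that $\varphi_k(y)-\varphi_k(y-1)\ge2\varphi_{k-1}(y)$ for every integer $y\ge1$. For $y=1$, the left side is at least $2^k-4=2\varphi_{k-1}(1)$.

For $y\ge2$, use that $\varphi_k'=k\varphi_{k-1}$ and that $\varphi_{k-1}$ has degree $k-3$ and nonnegative coefficients. This gives
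$$\varphi_k(y)-\varphi_k(y-1)\ge k\,\varphi_{k-1}(y)\int_0^1(1-t/2)^{k-3}\,dt=\frac{2k(1-2^{2-k})}{k-2}\,\varphi_{k-1}(y)\ge2\varphi_{k-1}(y).$$

For $y\ge1$, the value $\varphi_j(y)$ increases with $j$. Positivity of (11) for $j=k$ therefore yields
$$\sum_i\varphi_j(y_i)\le\sum_i\varphi_{k-1}(y_i)<\frac a2<a_2-1.$$
Thus $q_j>0$ for all $2\le j\le k-1$, and $H_x$ is $(k-1)$-Fano. ∎
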